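\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[left=3.2cm,right=3.2cm,top=4cm,bottom=4cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\sE}{\mathsf E}
\newcommand{\sP}{\mathsf P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\dif}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

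\begin{document}

\title[The zeroth law for stochastic 3D Navier--Stokes equations]{The zeroth law of turbulence for smooth stationary solutions of the stochastic 3D Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the zeroth law of turbulence for a family of smooth ergodic stationary solutions to the three dimensional Navier--Stokes equations on the torus, driven by a fixed smooth additive white-in-time noise and a smooth stationary body force. The body force depends on the viscosity $\nu$ only through a correction of size $O(\nu^{1-\eta})$ in every $C^k$, for every $\eta>0$. The velocity has exponential moments bounded independently of $\nu$, while the mean dissipation converges to the rate at which the noise injects energy. The solutions obey the Kolmogorov $4/5$ law and accumulate at ergodic stationary solutions to the stochastic Euler equations which dissipate energy. They do not depend on the third coordinate and carry a nonzero mean flow, and the noise is degenerate. The construction sends an irrotational stream through finer and finer grids of steady vortex pairs, which need almost no force to be maintained.
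\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

A turbulent fluid which is stirred at large scales keeps a finite kinetic energy, however small its viscosity. This observation is the starting point of Kolmogorov's theory \cite{Fri95}. Its standard mathematical setting is the system
\begin{equation}\label{ns}
\begin{aligned}
\dif u+\Div(u\otimes u)\,\dif t+\nabla P\,\dif t&=\nu\Delta u\,\dif t+f^\nu\,\dif t+\dif B,\\
\Div u&=0,
\end{aligned}
\end{equation}
on $\T^3=(\R/2\pi\Z)^3$. Here $B$ is a spatially smooth Wiener process independent of $\nu$, and $f^\nu$ is a smooth body force. Let $\langle\cdot\rangle$ denote the expectation of the spatial average. By It\^o's formula, a smooth statistically stationary solution satisfies
\begin{equation}\label{balance}
\nu\langle|\nabla u|^2\rangle=\eps+\langle f^\nu\cdot u\rangle,\qquad \eps:=\tfrac12\langle|B(1)|^2\rangle .
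\end{equation}
A family of stationary solutions obeys the \emph{zeroth law of turbulence} if
\begin{equation}\label{zeroth}
\limsup_{\nu\to0}\,\langle|u^\nu|^2\rangle<\infty,\qquad \liminf_{\nu\to0}\,\nu\langle|\nabla u^\nu|^2\rangle>0 .
\end{equation}
Since the noise supplies energy at the fixed rate $\eps$, the difficulty lies in the first bound. The linear Stokes system has energy of order $\nu^{-1}$, so any improvement has to come from the nonlinearity.

Hofmanov\'a, Zhu and Zhu \cite{HZZ22} constructed, for $f^\nu=0$, infinitely many ergodic stationary solutions to \eqref{ns} with energy bounded uniformly in $\nu$. They also passed to the limit in order to solve the stochastic Euler equations. Their solutions come from convex integration. They are in general not Leray solutions, and \eqref{balance} is not available for them. This leaves the following questions about solutions which do satisfy the energy balance.
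\begin{enumerate}
\item[(i)] Can stationary solutions with smooth forcing obey \eqref{zeroth}?
\item[(ii)] Can they converge, as $\nu\to0$, to a stationary solution of the stochastic Euler equations which dissipates the injected energy?
\item[(iii)] Can they obey the Kolmogorov $4/5$ law?
\end{enumerate}
To the best of our knowledge, the earlier results are as follows.
\begin{itemize}
\item For $f^\nu=0$, Bedrossian, Coti Zelati, Punshon-Smith and Weber \cite{BCPW19} derived the $4/5$ law from the hypothesis $\nu\langle|u^\nu|^2\rangle\to0$. No solutions satisfying it are known, see \cite{HPZZ23,LLW26}. Non-unique ergodicity of smooth solutions was recently proved for degenerate noise in two dimensions \cite{HS26,LLS26}, where \eqref{zeroth} fails.
\item For deterministic forces, anomalous dissipation in finite time was established by Bru\`e and De Lellis \cite{BDL23}, see also \cite{BCCDS24,EL23,JS24,Li26}. Cheskidov \cite{Che23} obtained it for long time averages, and a time-integrated $4/5$ law was proved in \cite{HPZZ23}. In these works the force depends on $\nu$, and its uniform bounds involve less than one spatial derivative.
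\item For passive scalars, anomalous dissipation is known for several constructed velocity fields \cite{AV25,DEIJ22,FM26} and for rough solutions of the 3D Euler equations \cite{BSW23}. Stationary scalars with a white-in-time source are studied in \cite{BBP22} for Navier--Stokes flows of fixed viscosity, and in \cite{Row25} for rough synthetic flows.
\end{itemize}

\subsection{Main results}

We answer (i), (ii) and (iii) affirmatively, with body forces which converge in $C^\infty$. The noise has the form
\begin{equation}\label{noise}
B(t,x)=\sum_{l=1}^{L}g_l(x_1,x_2)\beta_l(t)\,e_3,
\end{equation}
where the $\beta_l$ are independent two-sided Brownian motions. The functions $g_l\in C^\infty(\T^2)$ are not all zero and satisfy
\begin{equation}\label{g}
\supp g_l\subset\{0\le x_1\le3\},\qquad g_l(x_1,x_2+\pi)=-g_l(x_1,x_2).
\end{equation}
Otherwise they are arbitrary. An example is $L=1$, $g_1=\chi(x_1)\cos x_2$ with a bump function $\chi$. We set $\bar Q:=\max\sum_lg_l^2$.

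\begin{definition}\label{d:stat}
Let $(\Omega,\mathcal F,(\mathcal F_t)_{t\in\R},\mathbf P)$ be a stochastic basis on which $B$ is a Wiener process. Let $(\vartheta_t)_{t\in\R}$ be an ergodic measure preserving flow on $\Omega$ with $B(s)\circ\vartheta_t=B(t+s)-B(t)$. A process $u$ is called ergodic stationary if it is adapted and $u(t)=u(0)\circ\vartheta_t$ a.s.\ for all $t$. It is called smooth if its paths belong to $C(\R;C^\infty(\T^3))$ and every norm $\|u(0)\|_{C^k}$ has finite moments of all orders.
\end{definition}

The law of $(u,B)$ is then shift invariant and ergodic in the sense of \cite{HZZ22}. By Birkhoff's theorem, the averages $\langle\cdot\rangle$ below are also almost sure long time averages. We abbreviate
\[
\Lambda_\nu:=\exp\sqrt{\log(1/\nu)},
\]
and note that every power of $\Lambda_\nu$ is $O(\nu^{-\eta})$ for every $\eta>0$.

\begin{theorem}\label{th:main}
There exist $\nu_0>0$, constants $C$ and $C_k$, and ergodic stationary forces $f$ and $f^\nu$, $0<\nu\le\nu_0$, with the following properties. The forces are divergence free, have zero spatial mean, are independent of $(\beta_l)$, and satisfy for every $\omega\in\Omega$ and $k\ge0$
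\begin{equation}\label{force}
\|f\|_{C^k(\R\times\T^3)}\le C_k,\qquad \|f^\nu-f\|_{C^k(\R\times\T^3)}\le C_k\,\nu\,\Lambda_\nu^{C_k}.
\end{equation}
For every noise \eqref{noise}--\eqref{g} and every $\nu\in(0,\nu_0]$, the system \eqref{ns} has a smooth ergodic stationary solution $u^\nu$ with spatial mean $-e_1$ such that
\begin{equation}\label{moments}
|u^\nu_1|+|u^\nu_2|\le C,\qquad \sup_{t,x}\E\exp\Big(\frac{|u^\nu_3(t,x)|}{4\sqrt{\bar Q}}\Big)\le4,
\end{equation}
and
\begin{equation}\label{diss}
\big|\nu\langle|\nabla u^\nu|^2\rangle-\eps\big|\le C\nu\Lambda_\nu^C .
\end{equation}
In particular, the zeroth law \eqref{zeroth} holds.
\end{theorem}

The next result concerns the stochastic Euler equations
\begin{equation}\label{euler}
\dif u+\Div(u\otimes u)\,\dif t+\nabla P\,\dif t=f\,\dif t+\dif B,\qquad \Div u=0 .
\end{equation}

\begin{theorem}\label{th:euler}
Every sequence $\nu\to0$ has a subsequence along which $u^\nu(t)\rightharpoonup u(t)$ weakly in $L^2(\Omega\times\T^3)$ for all $t$. The limit is an ergodic stationary, analytically weak solution to \eqref{euler} with paths in $L^2_{\rm loc}(\R;L^2)\cap C(\R;H^{-1})$. It satisfies $\langle|u|^p\rangle<\infty$ for all $p<\infty$ and $\langle f\cdot u\rangle=0$.
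\end{theorem}

The mean energy of $u$ is constant although the forcing supplies energy at the rate $\eps>0$. Hence $u$ dissipates at exactly this rate.

For the last result, let $\delta_hu=u(\cdot+h)-u$ and let $\dif n$ be the uniform probability measure on $\mathbb S^2$. Define
\[
S^\nu_0(\rho)=\int_{\mathbb S^2}\big\langle|\delta_{\rho n}u^\nu|^2\,\delta_{\rho n}u^\nu\cdot n\big\rangle\,\dif n,\qquad
S^\nu_\parallel(\rho)=\int_{\mathbb S^2}\big\langle(\delta_{\rho n}u^\nu\cdot n)^3\big\rangle\,\dif n .
\]

\begin{theorem}\label{th:45}
There is a constant $C$, depending only on the noise, such that for $0<\nu\le\nu_0$ and $0<\rho\le1$
\[
\Big|\frac{S^\nu_0(\rho)}{\rho}+\frac43\eps\Big|+\Big|\frac{S^\nu_\parallel(\rho)}{\rho}+\frac45\eps\Big|\le C\Big(\rho^2+\frac{\sqrt\nu}{\rho}\Big).
\]
Thus the $4/3$ and $4/5$ laws hold in the range $\sqrt\nu\ll\rho\ll1$.
\end{theorem}

\begin{remark}
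The force and the mean flow can be made arbitrarily small. Indeed, $\lambda u(\lambda t)$ solves \eqref{ns} with viscosity $\lambda\nu$, force $\lambda^2f^\nu(\lambda t)$ and noise $\lambda B(\lambda t)$. Since the amplitude in \eqref{noise} is arbitrary, the theorems hold for any $\lambda\in(0,1]$ with mean velocity $-\lambda e_1$ and limit force $\lambda^2f(\lambda t)$. One only has to replace $\bar Q$ by $\bar Q/\lambda$ and let $\nu_0$ and the constants depend on $\lambda$.
\end{remark}

\begin{remark}
We do not settle the case $f^\nu=0$, nor do we remove the correction $f^\nu-f$. Our solutions are independent of $x_3$, and we make no claim about their stability. In this class some body force is necessary: without it, the horizontal velocity of a stationary solution is constant and the energy is of order $\nu^{-1}$. The mean flow can be removed by a Galilean transformation, but then the forcing moves at constant speed. Finally, we prove only weak convergence in Theorem~\ref{th:euler}.
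\end{remark}

Let us describe the method. As in \cite{JY21,BDL23}, we take $u=(v,\theta)$, where $v$ is a planar flow and $\theta$ is a passive scalar. The earlier constructions rapidly switch fine shears or eddies on and off, and this is why their forces are rough. We keep the small-scale vorticity permanently inside steady vortex pairs. These are arranged in grids of decreasing mesh, through which a uniform stream passes. A grid solves the Euler equations up to an exponentially small error, so the force essentially has to compensate only for its viscous decay.

A particle which crosses a grid is delayed by an amount depending on its streamline. This is the drift of Darwin \cite{Dar53}, whose role in stirring was studied in \cite{TC10}. It converts a transversal separation of two particles into a much larger separation of their arrival times. Weak and smooth random shears between the grids convert the latter back into a transversal separation. After about $\sqrt{\log(1/\nu)}$ such stages, which take a bounded total time, the molecular separation $\sqrt\nu$ has become macroscopic. The link between such a separation and anomalous dissipation is known \cite{DE17} and was used for a steady flow in \cite{JS24}. Randomized shears go back to \cite{Pie94}.

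The scalar may remain trapped in a vortex for a very long time. We deal with this by a maximum principle for its pointwise variance. This is where the support condition in \eqref{g} is needed, since it keeps the noise out of the vortices.

\subsection*{Organization of the paper}
Section~\ref{s:not} fixes the notation. In Section~\ref{s:flow} we construct the planar flow and prove the uniform variance bound. Theorems~\ref{th:main}, \ref{th:euler} and \ref{th:45} are deduced in Sections~\ref{s:ns}, \ref{s:eu} and \ref{s:45}. The vortex grids are built in Appendix~\ref{s:A} and estimated in Appendix~\ref{s:B}.

\section{Notations}\label{s:not}

\subsection{Function spaces}
Points of $\T^2$ are written $z=(x,y)$, where $x=x_1$ and $y=x_2$. We denote by $\mathbb P$ the Helmholtz projection and by $|A|$ the Lebesgue measure of a set $A$. A divergence free field $F$ on $\T^2$ with zero mean satisfies $\|F\|_{C^k}\le C_k\|\curl F\|_{C^k}$. Constants $C$, $C_k$ may change from line to line and never depend on $\nu$ or on the random variables.

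\subsection{Probabilistic elements}
Let $\xi=(\xi_{j,k},\xi'_{j,k})_{j\in\mathbb N,\,k\in\Z}$ be independent random variables, uniformly distributed on $[-1,1]$ and independent of $(\beta_l)$. The variables with a given second index $k$ form the \emph{block} $k$. The planar flow at time $t$ will depend only on the blocks with $|t-k|<2$.

We write $\E_t$ for the integration over the blocks with $k+2\le t$, all the other blocks being frozen. Thus $\E_t$ does not act on the flow at times $\ge t$. The letters $W,W_1,W_2$ denote independent auxiliary planar Brownian motions, and $\sE$ is the expectation with respect to them.

\section{The planar flow}\label{s:flow}

A field $u=(v,\theta)$ independent of $x_3$ solves \eqref{ns} with a horizontal force provided
\begin{align}
\p_tv+\mathbb P(v\cdot\nabla v)&=\nu\Delta v+f^\nu,\qquad\Div v=0,\label{planar}\\
\dif\theta+v\cdot\nabla\theta\,\dif t&=\nu\Delta\theta\,\dif t+\textstyle\sum_lg_l\,\dif\beta_l.\label{scalar}
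\end{align}
This section is devoted to the following two propositions.

\begin{proposition}\label{p:flow}
There exist $\nu_0>0$ and divergence free fields $v^\nu,f^\nu,f$ on $\R\times\T^2$, $0<\nu\le\nu_0$, which are functions of $\xi$, such that the following holds for every $\xi$. The pair $(v^\nu,f^\nu)$ solves \eqref{planar}, and the forces have zero mean and satisfy \eqref{force}. The velocity is $\pi$-periodic in $y$, has mean $-e_1$, converges pointwise as $\nu\to0$, and satisfies
\begin{equation}\label{vbound}
|v^\nu|\le C,\qquad\|v^\nu\|_{C^k(\R\times\T^2)}\le C_k\Lambda_\nu^{C_k}.
\end{equation}
A unit shift of time acts on these fields as the shift of the blocks.
\end{proposition}

Let $\cS_{t,s}$ be the solution operator of $\p_t+v^\nu\cdot\nabla-\nu\Delta$. The $g_l$ have zero mean. Hence the Poincar\'e inequality, parabolic regularity and \eqref{vbound} give
\begin{equation}\label{decay}
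\|\cS_{t,s}g_l\|_{C^k}\le C(\nu,k,g_l)\,e^{-\nu(t-s)},
\end{equation}
uniformly in $\xi$. We may therefore define
\begin{equation}\label{K}
K(z,z',t):=\sum_l\int_{-\infty}^t(\cS_{t,s}g_l)(z)\,(\cS_{t,s}g_l)(z')\,\dif s,\qquad K(z,t):=K(z,z,t).
\end{equation}
This will be the covariance of $\theta(t)$ conditionally on $\xi$.

\begin{proposition}\label{p:var}
For the flow of Proposition~\ref{p:flow} and every $\nu\in(0,\nu_0]$,
\[
M:=\sup_{z,t,\xi}\E_tK(z,t)\le16\,\bar Q .
\]
\end{proposition}

\subsection{Building blocks and choice of parameters}\label{s:par}

The next lemma, proved in the appendices, contains all that we need about a grid. The function $T$ describes the time needed to cross it, and $\cB$ is a small set of exceptional streamlines.

\begin{lemma}\label{l:grid}
Let $r=2^{-j}$ with $j$ sufficiently large, $\ell=r^{26}$ and $N=r^{-4}$. There exist a smooth divergence free field $b_r$ on $\R\times(\R/2\pi\ell\Z)$, a $2\pi$-periodic Borel set $\cB\subset\R$ and a $2\pi$-periodic function $T$ on $\R\setminus\cB$ with the following properties. The constants are independent of $r$.
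\begin{enumerate}
\item[(a)] The field $b_r-e_1$ has zero integral and is supported in $\{\ell\le x\le2r^{21}-\ell\}$. Moreover,
\[
\|b_r\|_{C^k}\le C_k\ell^{-k},\qquad\|\curl(b_r\cdot\nabla b_r)\|_{C^k}\le C_k\ell^{-k-2}e^{-1/(2r)}.
\]
\item[(b)] We have $|\cB\cap[0,2\pi]|\le Cr$, and $|\{c\in[0,2\pi]\setminus\cB:T(c)\in I\}|\le C|I|/r$ for every interval $I$.
\item[(c)] Let $0<\nu\le\ell^4$ and $c\notin\cB$, and let $\dif Z=b_r(Z)\,\dif s+\sqrt{2\nu}\,\dif W$, $Z(0)=(0,\ell c)$. With probability at least $1-Cr$, the process $Z$ first reaches $\{x=2r^{21}\}$ at a time $\zeta\le r^{19}$, has not visited $\{x<-\ell\}$ before, and
\[
|\zeta-N\ell\,T(c)|\le\sqrt\nu .
\]
\end{enumerate}
\end{lemma}

We put
\[
r_j=2^{-j},\quad\ell_j=r_j^{26},\quad p_j=5+\frac1j,\quad w_j=p_{j-1}-p_j=\frac1{j(j-1)},\quad q_j=p_{j-1}-2r_j^{21}.
\]
The strip $p_j\le x\le p_{j-1}$ is the \emph{stage} $j$. It will contain a shear, followed by a grid which occupies $q_j\le x\le p_{j-1}$.

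The parameters are chosen in the following order. First, $j_0\ge25$ is a large universal integer. In particular, Lemma~\ref{l:grid} applies and $2r_j^{21}+r_j^{19}\le w_j/8$ for $j\ge j_0$. Next, the amplitudes of the shears are
\[
a_{j_0}=8\pi\,r_{j_0}^{-25},\qquad a_j=r_j\quad(j>j_0).
\]
The finest grid used at viscosity $\nu$ has the index
\[
n=n(\nu)=j_0+1+\Big\lceil\sqrt{\log_2(1/\nu)}\,\Big\rceil .
\]
Then $\ell_n^{-1}\le C\Lambda_\nu^C$. Finally, $\nu_0$ is so small that
\begin{equation}\label{nu}
\nu^{1/4}\le\ell_n\qquad\text{for all }\nu\le\nu_0 .
\end{equation}

The separation which we expect at the entrance of stage $j$ is
\[
d_j:=\min\Big\{r_j^{25},\ r_n\sqrt\nu\prod_{i=j+1}^nr_i^{-1}\Big\},\qquad j_0\le j\le n .
\]
Using $j_0\ge25$, \eqref{nu} and $\sum_{i=j_0+1}^{n-1}i\ge\frac12\log_2(1/\nu)$, we find
\begin{equation}\label{d}
d_n=r_n\sqrt\nu,\qquad r_j\sqrt\nu\le d_j\le\ell_j/r_j,\qquad d_{j-1}\le d_j/r_j,\qquad d_{j_0}=r_{j_0}^{25}.
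\end{equation}

\subsection{Proof of Proposition~\ref{p:flow}}

For $j\ge j_0$, let $\chi_j\ge0$ be smooth with integral one, supported in $[p_j+w_j/4,\,p_j+w_j/2]$, and such that $\|\chi_j\|_{C^k}\le C_kw_j^{-k-1}$. Let $\chi_*$ be smooth with integral one and supported in $[2,5/2]$. All these functions are extended periodically. Fix $\varpi\in C_c^\infty((-2,2))$ with $\varpi=1$ on $[-1,1]$, and define
\[
U(t,x)=\sum_{j\ge j_0}a_j\big(\chi_j(x)-\chi_*(x)\big)\sum_{k\in\Z}\varpi(t-k)\big(\xi_{j,k}+(t-k)\xi'_{j,k}\big).
\]
The only purpose of $\chi_*$ is to give $U$ zero mean. The $a_j$ decay exponentially and the $w_j$ polynomially, so $\|U\|_{C^k}\le C_k$.

For $j>j_0$, let $b_j$ be the field on $\T^2$ which equals $b_{r_j}(x-q_j,y)$ for $q_j\le x\le p_{j-1}$ and $e_1$ elsewhere. It is $\pi$-periodic in $y$ because $1/\ell_j$ is an even integer. We set
\begin{equation}\label{b}
b^\nu=e_1+Ue_2+\sum_{j_0<j\le n}(b_j-e_1),\qquad v^\nu=-b^\nu .
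\end{equation}
The terms added to $e_1$ have disjoint supports. This gives \eqref{vbound}, the pointwise convergence, and
\[
\p_tv^\nu+v^\nu\cdot\nabla v^\nu=(\p_xU-\p_tU)e_2+\sum_{j_0<j\le n}b_j\cdot\nabla b_j .
\]
Hence \eqref{planar} holds with
\[
f:=(\p_xU-\p_tU)e_2+\sum_{j>j_0}\mathbb P(b_j\cdot\nabla b_j),\qquad
f^\nu:=f-\sum_{j>n}\mathbb P(b_j\cdot\nabla b_j)-\nu\Delta v^\nu .
\]
Both forces have zero mean. By Lemma~\ref{l:grid}(a),
\[
\|\mathbb P(b_j\cdot\nabla b_j)\|_{C^k}\le C_k\,2^{26j(k+2)}\exp(-2^{j-1}).
\]
The sum of these bounds over $j>j_0$ is finite. Their sum over $j>n$ is at most $C_k\exp(-2^{n-1})\le C_k\nu$. Together with \eqref{vbound}, this proves \eqref{force}. The remaining assertions are clear from the construction.\qed

\subsection{Separation of two particles}\label{s:sep}

Given $(z,t)$, the backward stochastic trajectories solve
\begin{equation}\label{sde}
\dif Z_i(s)=b^\nu\big(t-s,Z_i(s)\big)\,\dif s+\sqrt{2\nu}\,\dif W_i(s),\qquad Z_i(0)=z,\qquad i=1,2 .
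\end{equation}
They represent the solution operator through $(\cS_{t,t-s}g)(z)=\sE\,g(Z_i(s))$. We lift their first coordinates $x_i(s)$ to $\R$. They move to the right and meet the stages in the order of decreasing $j$.

In this subsection $z=(x_0,y_0)$ with $0\le x_0\le3$. We put
\[
s_0=5-x_0,\qquad s_1=s_0+3\le8,\qquad k=\lfloor t-s_0\rfloor .
\]
Since $s_0\ge2$, we have
\begin{equation}\label{block}
t-s_1<k-2,\qquad k+2\le t-s_0+2\le t,\qquad |t-s-k|\le1\quad\text{for }s\in[s_0,s_0+1].
\end{equation}
We freeze all blocks except the block $k$, whose variables we abbreviate by $(\xi_j,\xi_j')$. Let $\sP$ be the joint law of these variables and of $W_1,W_2$.

\begin{lemma}\label{l:sep}
There is an event $E$ with $\sP(E)\ge3/4$ on which
\[
Z_i(s_1)=z_i+a_{j_0}m_i\big(\xi_{j_0}+t_i\xi'_{j_0}\big)e_2,\qquad i=1,2,
\]
with $m_i\in[1/2,2]$, $|t_i|\le1$ and $|t_1-t_2|\ge r_{j_0}^{25}$. The event $E$ and the random variables $z_i,m_i,t_i$ do not depend on $(\xi_{j_0},\xi'_{j_0})$.
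\end{lemma}

\begin{proof}
The constants in this proof do not depend on $j_0$.

Outside the grids, the first component of $b^\nu$ equals one. Suppose that a particle is on the line $x=p$ at a stopping time $\tau$, and let $p<q\le p+6$. Its \emph{free run} from $p$ to $q$ is the process
\[
\bar x(s)=p+s+\sqrt{2\nu}\,\big(W_i(\tau+s)-W_i(\tau)\big)\cdot e_1,
\]
stopped at the first time $\zeta$ at which it equals $q$. We call the run \emph{regular} if $|\bar x(s)-p-s|\le\nu^{1/4}$ for all $s\le\zeta$. By Doob's inequality, a run is irregular with probability at most $C\sqrt\nu$. A regular run satisfies $|\zeta-(q-p)|\le\nu^{1/4}$. It coincides with $x_i(\tau+\cdot)$ if the first component of $b^\nu$ equals one for $p-\nu^{1/4}\le x\le q$. This will be so for all runs below, by \eqref{nu} and the margins of width $\ell_j$ in Lemma~\ref{l:grid}(a).

Let $\tau_{i,j}$ be the first time at which $x_i=p_j$, and let $D_j=\tau_{2,j}-\tau_{1,j}$. We construct events $E_n\supset E_{n-1}\supset\dots\supset E_{j_0}$. The event $E_j$ will be determined by the two paths up to the times $\tau_{i,j}$, and on it
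\begin{equation}\label{inv}
s_0\le\tau_{i,j}\le s_0+\frac2j,\qquad x_i>-\frac14\ \text{ on }[0,\tau_{i,j}],\qquad x_i>\frac52\ \text{ on }[s_0-2,\tau_{i,j}].
\end{equation}

Property \eqref{inv} has an important consequence. Up to time $\tau_{i,j}$, the particle has not touched $\supp\chi_m$ for any $m\le j$. It has touched $\supp\chi_*$ only at times $s<s_0-2$, at which the block $k$ does not contribute to $b^\nu(t-s)$ by \eqref{block}. Therefore $E_j$, and on it the stopped paths, do not depend on $(\xi_m,\xi_m')$ for $m\le j$. By the strong Markov property, the increments of $W_1,W_2$ after $\tau_{1,j},\tau_{2,j}$ are independent Brownian motions. They are independent of the stopped paths and of $\xi$.

We keep track of the quantity
\[
\alpha_j:=\sP(E_j^c)+\sup_{c\in\R}\sP\big(E_j\cap\{|D_j-c|\le d_j\}\big).
\]

\smallskip\noindent\emph{Step 1: the initial separation.}
Let $E_n$ be the event that both free runs from $x_0$ to $p_n$ are regular. Then \eqref{inv} holds. The durations of the two runs are independent and have the density
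\[
\frac{\lambda}{\sqrt{4\pi\nu s^3}}\exp\Big(-\frac{(\lambda-s)^2}{4\nu s}\Big)\le\frac C{\sqrt\nu},\qquad\lambda=p_n-x_0\in[2,6].
\]
Hence \eqref{d} gives $\alpha_n\le C\sqrt\nu+Cd_n/\sqrt\nu\le Cr_n$.

\smallskip\noindent\emph{Step 2: the effect of a shear.}
Let $j_0<j\le n$ and suppose that $E_j$ has been constructed. We drop the index $j$ from $r,\ell,d,\xi,\xi'$, and we take $N,T,\cB$ from Lemma~\ref{l:grid}. Let $\bar x_i$ be the free runs from $p_j$ to $q_j$ starting at the times $\tau_{i,j}$, and let $\zeta_i$ be their durations. For a regular run we put
\[
m_i=\int_0^{\zeta_i}\chi_j(\bar x_i(s))\,\dif s,\qquad\mu_i=\frac1{m_i}\int_0^{\zeta_i}s\,\chi_j(\bar x_i(s))\,\dif s,
\]
and for an irregular one we put $\mu_i=0$. We have $|m_i-1|\le Cj^4\nu^{1/4}$, so $m_i\in[1/2,2]$ by \eqref{nu} once $j_0$ is large.

Suppose that $E_j$ occurs and both runs are regular. They take place during the interval $[s_0,s_0+1]$, on which $\varpi(t-s-k)=1$. Hence particle $i$ arrives at $x=q_j$ at the height $y=\ell c_i$, where
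\begin{equation}\label{ci}
c_i=\bar c_i+\frac{rm_i}{\ell}\,(\xi+t_i\xi'),\qquad t_i=t-k-\tau_{i,j}-\mu_i\in[-1,1].
\end{equation}
The quantities $\bar c_i$, $m_i$, $t_i$ and the arrival times $\tau_{i,j}+\zeta_i$ do not depend on $(\xi,\xi')$. Note that $t_1-t_2=D_j+\mu_2-\mu_1$.

\smallskip\noindent\emph{Step 3: the event $E_{j-1}$.}
Let $E_{j-1}$ be the part of $E_j$ on which the following four conditions hold.
\begin{enumerate}
\item Both runs are regular.
\item $|t_1-t_2|>d$.
\item $c_1,c_2\notin\cB$.
\item Both particles then cross the grid as in Lemma~\ref{l:grid}(c).
\end{enumerate}
The stage takes time at most $w_j+\nu^{1/4}+r^{19}\le2w_j$, so \eqref{inv} holds with $j-1$ in place of $j$.

We estimate the probability lost through each condition, given the previous ones. For (1) it is at most $C\sqrt\nu$. For (2) it is at most $\sup_c\sP(E_j\cap\{|D_j-c|\le d\})$, since $\mu_2-\mu_1$ is independent of $(E_j,D_j)$. For (3), fix all variables except $\xi$. Then $c_i$ is uniformly distributed on an interval of length at least $r/\ell\ge2\pi$, so the loss is at most $Cr$ by Lemma~\ref{l:grid}(b). For (4) it is at most $Cr$ by Lemma~\ref{l:grid}(c) and the strong Markov property. Altogether,
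\begin{equation}\label{loss}
\sP(E_{j-1}^c)\le\alpha_j+Cr .
\end{equation}

\smallskip\noindent\emph{Step 4: the effect of a grid.}
On $E_{j-1}$ we have
\[
\big|D_{j-1}-D'-N\ell\big(T(c_2)-T(c_1)\big)\big|\le2\sqrt\nu\le2d/r,\qquad D':=D_j+\zeta_2-\zeta_1 .
\]
Fix $c\in\R$. Since $d_{j-1}\le d/r$, the event $E_{j-1}\cap\{|D_{j-1}-c|\le d_{j-1}\}$ implies
\begin{equation}\label{small}
c_1,c_2\notin\cB,\qquad\Big|T(c_2)-T(c_1)-\frac{c-D'}{N\ell}\Big|\le\frac{3d}{rN\ell}=\frac{3r^3d}{\ell}.
\end{equation}
We freeze all variables except $(\xi,\xi')$ and assume that $E_j$, (1) and (2) hold. We then bound the probability of \eqref{small} with respect to $(\xi,\xi')$.

Pass to the coordinates $(\xi+t_1\xi',\xi')\in[-2,2]\times[-1,1]$. This change has unit Jacobian. Fixing the first coordinate fixes $c_1$. By Lemma~\ref{l:grid}(b), the values of $c_2$ allowed by \eqref{small} then form a periodic set of measure at most $Cr^2d/\ell$ per period. By \eqref{ci}, $c_2$ is an affine function of $\xi'$ whose slope has modulus $rm_2|t_1-t_2|/\ell\ge rd/(2\ell)$. The admissible $\xi'\in[-1,1]$ therefore have measure at most
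\[
C\,\frac{r^2d}{\ell}\Big(1+\frac{\ell}{rd}\Big)\le Cr,
\]
where we used $d\le\ell/r$. Combined with \eqref{loss}, this gives $\alpha_{j-1}\le\alpha_j+Cr_j$. By induction,
\[
\alpha_{j_0}\le C\sum_{j>j_0}r_j=Cr_{j_0}.
\]

\smallskip\noindent\emph{Step 5: the last shear.}
Start the free motions $\bar x_i$ at $p_{j_0}$ at the times $\tau_{i,j_0}$, and do not stop them. We now call them regular if $|\bar x_i(s)-p_{j_0}-s|\le\nu^{1/4}$ for all $s\le3$. Define $m_i,\mu_i,t_i$ as in Step 2, with $j=j_0$ and with the integrals taken over $[0,1]$. Let $E$ be the part of $E_{j_0}$ on which both motions are regular and $|t_1-t_2|>d_{j_0}=r_{j_0}^{25}$. As in Step 3,
\[
\sP(E^c)\le\alpha_{j_0}+C\sqrt\nu\le Cr_{j_0}\le1/4
\]
if $j_0$ is large.

On $E$ we have $2\le s_1-\tau_{i,j_0}\le3$. So both particles cross $\supp\chi_{j_0}$ completely, and they do so during $[s_0,s_0+1]$. Up to time $s_1$ they stay in $\{x\le8.1\}$. Since $8.1<2+2\pi$, they meet no further shear or grid. The formula for $Z_i(s_1)$ follows as in \eqref{ci}.
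\end{proof}

\subsection{Proof of Proposition~\ref{p:var}}

By \eqref{decay}, $M$ is finite. Let $M_0$ be the same supremum restricted to points $z$ of the slab $\{0\le x\le3\}$. Put $Q(z,z')=\sum_lg_l(z)g_l(z')$, so that $|Q|\le\bar Q$.

\smallskip\noindent\emph{Step 1: $M=M_0$.}
Differentiating \eqref{K} gives
\[
(\p_t+v^\nu\cdot\nabla-\nu\Delta)K(z,t)=Q(z,z)-2\nu\sum_l\int_{-\infty}^t|\nabla\cS_{t,s}g_l|^2\,\dif s .
\]
By \eqref{g}, the right hand side is nonpositive outside the slab. Let $Z$ solve \eqref{sde} from an arbitrary point $z$, and let $\tau$ be its hitting time of the slab. This time is a.s.\ finite, since $Z$ is a nondegenerate diffusion on $\T^2$ with bounded drift. As $K$ is bounded, It\^o's formula yields
\[
K(z,t)\le\sE\,K\big(Z(\tau),t-\tau\big)=\sum_{m\in\Z}\sE\Big[\mathbf 1_{\{\lfloor t-\tau\rfloor=m\}}K\big(Z(\tau),t-\tau\big)\Big].
\]
The event $\{\lfloor t-\tau\rfloor=m\}$, and on it the pair $(\tau,Z(\tau))$, depend only on the flow at times $\ge m$. They are thus unaffected by the blocks with $k+2\le m$. These are exactly the blocks integrated by $\E_{t-\tau}$ on this event. Integrating over them first, we obtain $\E_tK(z,t)\le M_0$.

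\smallskip\noindent\emph{Step 2: contraction.}
Let $z$ lie in the slab, and use the notation of Section~\ref{s:sep}. Split the integral \eqref{K} at $t-s_1$ and represent the two factors by $Z_1$ and $Z_2$. This gives
\[
K(z,t)=\sE\,K\big(Z_1(s_1),Z_2(s_1),t-s_1\big)+\sE\int_0^{s_1}Q\big(Z_1(s),Z_2(s)\big)\,\dif s .
\]
The last term is at most $8\bar Q$. The trajectories up to time $s_1$ are unaffected by $\E_{t-s_1}$. Therefore
\begin{equation}\label{rec}
\E_tK(z,t)\le\E_t\,\sE\,\bar K\big(Z_1(s_1),Z_2(s_1)\big)+8\bar Q,\qquad\bar K:=\E_{t-s_1}K(\cdot,\cdot,t-s_1).
\end{equation}
The function $\bar K$ has three properties. By the Cauchy--Schwarz inequality, $|\bar K|\le M$. By \eqref{g} and the $\pi$-periodicity of $v^\nu$, we have $\bar K(z,z'+\pi e_2)=-\bar K(z,z')$. By \eqref{block}, $\bar K$ does not depend on the block $k$, whereas $\E_t$ does integrate over this block.

We freeze the other blocks and apply Lemma~\ref{l:sep}. The complement of $E$ contributes at most $M/4$ to the expectation in \eqref{rec}. On $E$, freeze everything except $\gamma=(\xi_{j_0},\xi'_{j_0})$, which is uniform on $\square=[-1,1]^2$. For $\gamma\in\R^2$ let
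\[
F(\gamma)=\bar K\big(z_1+a_{j_0}m_1(\gamma_1+t_1\gamma_2)e_2,\ z_2+a_{j_0}m_2(\gamma_1+t_2\gamma_2)e_2\big).
\]
Choose $h\in\R^2$ with $h_1+t_1h_2=0$ and $a_{j_0}m_2(h_1+t_2h_2)=\pi$. Then $F(\gamma+h)=-F(\gamma)$, and
\[
|h_1|\le|h_2|\le\frac{2\pi}{a_{j_0}r_{j_0}^{25}}=\frac14 .
\]
The symmetric difference of $\square$ and $\square+h$ has area at most $4(|h_1|+|h_2|)\le2$. Hence
\[
\Big|\frac14\int_\square F\Big|=\frac18\Big|\int_\square F-\int_{\square+h}F\Big|\le\frac M4 .
\]
Thus \eqref{rec} gives $M_0\le M/2+8\bar Q$. By Step 1, $M\le16\bar Q$.\qed

\section{Stationary solutions to the stochastic Navier--Stokes system}\label{s:ns}

\begin{proof}[Proof of Theorem~\ref{th:main}]
To make the flow stationary in continuous time, let $\omega_0$ be uniform on $[0,1)$ and independent of $\xi$ and $(\beta_l)$. Replace $t$ by $t+\omega_0$ in $v^\nu$, $f^\nu$ and $f$. The bounds of Section~\ref{s:flow} hold for every value of $\omega_0$.

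Time shifts act on $(\omega_0,\xi)$ as the suspension of a Bernoulli shift, which is ergodic. They act on the increments of $(\beta_l)$ as a mixing flow. The product $(\vartheta_t)$ of these two flows is therefore ergodic. Let $(\mathcal F_t)$ be the augmented filtration generated by $(\omega_0,\xi)$ and by the increments of $(\beta_l)$ up to time $t$. Define
\[
\theta^\nu(t)=\sum_l\int_{-\infty}^t\cS_{t,s}g_l\,\dif\beta_l(s),\qquad u^\nu=(v^\nu,\theta^\nu).
\]
By \eqref{decay}, $\theta^\nu$ is a smooth ergodic stationary solution to \eqref{scalar} with zero mean. Hence $u^\nu$ is such a solution to \eqref{ns}, with mean $-e_1$.

It\^o's formula for $\|\theta^\nu\|_{L^2}^2$ and stationarity give $\nu\langle|\nabla\theta^\nu|^2\rangle=\eps$. By \eqref{vbound}, $\nu\langle|\nabla v^\nu|^2\rangle\le C\nu\Lambda_\nu^C$. This proves \eqref{diss}.

It remains to prove the exponential moment in \eqref{moments}. We may fix $\omega_0$, say $\omega_0=0$. Conditionally on $\xi$, the variable $\theta^\nu(t,z)$ is a centered Gaussian with variance
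\[
K(z,t)=\int_{-\infty}^ta(s)\,\dif s,\qquad a(s):=\sum_l(\cS_{t,s}g_l)(z)^2 .
\]
The operator $\cS_{t,s}$ is Markovian and is unaffected by $\E_s$. Jensen's inequality and Proposition~\ref{p:var} give
\[
\E_s\int_{-\infty}^sa(s')\,\dif s'\le\cS_{t,s}\big[\E_sK(\cdot,s)\big](z)\le16\bar Q .
\]
Moreover, $a(s')$ is unaffected by $\E_s$ for $s'\ge s$. As in Khas'minskii's lemma \cite{Kha59}, we integrate out the earliest time first and obtain
\[
\E K(z,t)^p=p!\int_{s_p<\dots<s_1<t}\E\big[a(s_1)\cdots a(s_p)\big]\,\dif s_1\cdots\dif s_p\le p!\,(16\bar Q)^p .
\]
Consequently,
\[
\E\cosh\Big(\frac{\theta^\nu(t,z)}{4\sqrt{\bar Q}}\Big)=\E\exp\Big(\frac{K(z,t)}{32\bar Q}\Big)\le\sum_{p\ge0}2^{-p}=2,
\]
which implies \eqref{moments}.
\end{proof}

\section{Stationary solutions to the stochastic Euler equations}\label{s:eu}

\begin{proof}[Proof of Theorem~\ref{th:euler}]
By Proposition~\ref{p:flow}, $v^\nu$ converges pointwise and boundedly to a stationary field $v$. Passing to the limit in \eqref{planar}, we see that $v$ is a weak solution to the planar Euler equations with force $f$.

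By \eqref{moments}, a subsequence of $\theta^\nu(0)$ converges weakly in $L^2(\Omega\times\T^2)$ to some $\theta(0)$. This limit is $\mathcal F_0$-measurable and belongs to every $L^p(\Omega\times\T^2)$, $p<\infty$. Put $\theta(t)=\theta(0)\circ\vartheta_t$. Since $\vartheta_t$ preserves $\mathbf P$, we have $\theta^\nu(t)\rightharpoonup\theta(t)$ for every $t$, and $\theta$ is ergodic stationary.

The product $v^\nu\theta^\nu$ converges weakly to $v\theta$. We can therefore pass to the limit in \eqref{scalar} and obtain, for every $t$ and almost surely,
\[
\theta(t)=\theta(0)-\int_0^t\Div(v\theta)\,\dif s+\sum_lg_l\beta_l(t).
\]
The right hand side defines a modification of $\theta$ which is continuous in $H^{-1}$. As $u=(v,\theta)$ is independent of $x_3$, the term $\p_3(\theta^2)$ vanishes. Hence $u$ solves \eqref{euler} in the analytically weak sense.

Finally, the energy balance for \eqref{planar} and stationarity give
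\[
\langle f\cdot u\rangle=\lim_{\nu\to0}\langle f^\nu\cdot v^\nu\rangle=\lim_{\nu\to0}\nu\langle|\nabla v^\nu|^2\rangle=0.\qedhere
\]
\end{proof}

\section{The Kolmogorov $4/3$ and $4/5$ laws}\label{s:45}

We follow the classical K\'arm\'an--Howarth--Monin argument \cite{Fri95,BCPW19}. The details are included because of the body force.

\begin{proof}[Proof of Theorem~\ref{th:45}]
We omit the superscript $\nu$ from $u$, $S_0$ and $S_\parallel$. Write $u'=u(\cdot+h)$, $R(h)=\langle u\cdot u'\rangle$ and $\eps_\nu=\nu\langle|\nabla u|^2\rangle$. It\^o's formula for the spatial average of $u\cdot u'$ and stationarity give
\[
\tfrac12\Div_h\langle|\delta_hu|^2\delta_hu\rangle+2\nu\Delta_hR+F(h)=0,
\]
where
\[
F(h)=\big\langle u\cdot\big(f^\nu(\cdot+h)+f^\nu(\cdot-h)\big)\big\rangle+\sum_l\langle g_l\,g_l(\cdot+h)\rangle .
\]
The function $F$ is even, and $F(0)=2\eps_\nu$ by \eqref{balance}. Its second derivatives are bounded by \eqref{force} and \eqref{moments}. So $F(h)=2\eps_\nu+O(|h|^2)$. Moreover,
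\[
\nu|\nabla R|\le\nu\langle|u|^2\rangle^{1/2}\langle|\nabla u|^2\rangle^{1/2}\le C\sqrt\nu .
\]
Integrating over the ball $|h|\le\rho$, we find
\begin{equation}\label{43}
S_0(\rho)=-\tfrac43\eps_\nu\rho+O(\rho^3+\sqrt\nu).
\end{equation}

Next let $c_{ijk}(h)=\langle u_iu_ju'_k\rangle$. With the summation convention, $\p_{h_k}c_{ijk}=0$. In particular, $c_{iik}$ has zero flux through spheres. Expanding the increments, we obtain
\[
S_\parallel(\rho)=6\int_{\mathbb S^2}c_{ijk}(\rho n)\,n_in_jn_k\,\dif n,\qquad S_0(\rho)=4\int_{\mathbb S^2}c_{iji}(\rho n)\,n_j\,\dif n .
\]
Since $\p_{h_k}(h_ih_jc_{ijk})=2h_jc_{iji}$, the divergence theorem gives
\[
\rho^4S_\parallel(\rho)=3\int_0^\rho s^3S_0(s)\,\dif s .
\]
With \eqref{43}, this yields $S_\parallel(\rho)=-\frac45\eps_\nu\rho+O(\rho^3+\sqrt\nu)$. It remains to note that $|\eps_\nu-\eps|\le C\sqrt\nu$ by \eqref{diss}.
\end{proof}

\appendix

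\section{A row of vortex pairs}\label{s:A}

We use a variational method of the kind developed for vortex rings and pairs in \cite{FB74,Nor75}. Points of the plane are denoted by $(X,Y)$, and $\Sigma=\R\times(0,\pi)$.

\begin{lemma}\label{l:row}
There is a function $\phi\in C^\infty(\R^2)$, even in $X$, odd and $2\pi$-periodic in $Y$, such that $\Psi=Y-\phi$ and $V=(\p_Y\Psi,-\p_X\Psi)$ have the following properties.
\begin{enumerate}
\item[(i)] $V\cdot\nabla\Delta\Psi=0$.
\item[(ii)] For large $|X|$ we have $\phi=\sum_{k\ge1}\hat\phi_ke^{-k|X|}\sin kY$, with $\hat\phi_1>0$.
\item[(iii)] $\Psi$ is harmonic near the set $\bar\Sigma\cap\{0\le\Psi\le\pi\}$. There is a finite set $\cZ_0$ with $\{0,\pi\}\subset\cZ_0\subset[0,\pi]$ such that $|V|\ge\dist(\Psi,\cZ_0)/C$ on this set.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h(s)=e^{-1/s}$ for $s>0$ and $h(s)=0$ otherwise, and let $H(s)=\int_0^sh$. We maximize the $C^1$ functional
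\[
J(\phi)=\int_\Sigma H(\phi-Y-1)\,\dif X\,\dif Y\qquad\text{over }\{\phi\in H^1_0(\Sigma):\|\nabla\phi\|_{L^2}\le1\}.
\]
The integrand is at most $\phi^4$, so the supremum is finite. It is positive because the admissible set contains functions which are unbounded above.

By taking absolute values and Steiner symmetrizing in $X$, we obtain a maximizing sequence of nonnegative functions which are even in $X$ and nonincreasing in $|X|$. On the boxes $I_m=(m,m+1)\times(0,\pi)$ these functions satisfy $\|\phi\|^2_{L^2(I_m)}\le C/(1+|m|)$. The inequality $\|\phi\|_{L^4(I_m)}^4\le C\|\phi\|^2_{L^2(I_m)}\|\phi\|_{H^1(I_m)}^2$ then gives $\int_{|X|>R}\phi^4\le C/R$. By local compactness, there is a maximizer $\phi\ge0$, even in $X$. Since $J'(\phi)\phi>0$, it solves
\[
-\Delta\phi=\lambda\,h(\phi-Y-1)\quad\text{in }\Sigma,\qquad\lambda>0 .
\]

The right hand side is bounded. By elliptic regularity, $\phi$ is Lipschitz on $\bar\Sigma$ and tends to zero as $|X|\to\infty$. The right hand side is therefore supported in a compact subset of $\Sigma$. It follows that $\phi$ is smooth and extends smoothly to an odd periodic function of $Y$. The strong maximum principle gives $\phi>0$ in $\Sigma$, and Fourier expansion gives (ii). In $\Sigma$ we have $\Delta\Psi=\lambda h(-\Psi-1)$, which yields (i).

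The same equation shows that $\Psi$ is harmonic in $\Sigma\cap\{\Psi>-1\}$ and near $\p\Sigma$. It is not locally constant there. Otherwise it would be constant on a component of $\Sigma\cap\{\Psi>-1\}$. That component would have no boundary in $\Sigma$ and would thus equal $\Sigma$, contradicting (ii).

So the critical points of $\Psi$ in $\bar\Sigma\cap\{0\le\Psi\le\pi\}$ are isolated. By (ii) they are finite in number. Let $\cZ_0$ consist of their values together with $0$ and $\pi$. At a critical point $z_*$ the holomorphic function $\Psi_Y+i\Psi_X$ vanishes to some finite order $m$. Nearby, $|\Psi-\Psi(z_*)|\le C|z-z_*|^{m+1}\le C|V|$. Away from the critical points $|V|$ is bounded below. This proves (iii).
\end{proof}

Fix $\chi\in C_c^\infty((-3/4,3/4))$ with $\chi=1$ on $[-1/2,1/2]$. For large $G$ put
\[
\Psi_G=Y-\chi(X/G)\phi,\qquad V_G=(\p_Y\Psi_G,-\p_X\Psi_G).
\]
By (i) and (ii), uniformly in $G$,
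\begin{equation}\label{trunc}
\|V_G\|_{C^k}\le C_k,\qquad\|V_G\cdot\nabla\Delta\Psi_G\|_{C^k}\le C_ke^{-G/2}.
\end{equation}
Let $\cZ=(\cZ_0\cup-\cZ_0)+2\pi\Z$ and $\delta(c)=\dist(c,\cZ)$.

\begin{lemma}\label{l:delay}
The following holds for all sufficiently large $G$, with $C$ independent of $G$. For $c\notin\cZ$, the trajectory of $V_G$ starting from $(-G,c)$ reaches $(G,c)$ after a time $T(c)$. The function $T$ is smooth on $\R\setminus\cZ$ and $2\pi$-periodic, and
\begin{equation}\label{T}
T(c)\le2G+C\delta(c)^{-2},\qquad|T'(c)|+|T''(c)|\le C\delta(c)^{-4},\qquad T''(c)\ge1/C .
\end{equation}
On the open set $\cO$ swept out by these trajectories, extended to all times, there is a smooth function $\Theta$ with
\[
V_G\cdot\nabla\Theta=1,\qquad|\nabla\Theta|+|\nabla^2\Theta|\le C\delta(\Psi_G)^{-4}.
\]
It equals $X+G$ for $X\le-3G/4$ and $X-G+T(\Psi_G)$ for $X\ge3G/4$.
\end{lemma}

\begin{proof}
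By symmetry it suffices to consider $c$ in one of the finitely many components $I$ of $(0,\pi)\setminus\cZ_0$. Let $A$ be a large constant and let $G\ge2A$. We let $\Theta$ be the time elapsed along the trajectory since it crossed $X=-G$.

\smallskip\noindent\emph{The outer parts.}
For $|X|\ge A$ the level set $\{\Psi_G=c\}$ is a graph $Y=\Upsilon(X,c)$. By Lemma~\ref{l:row}(ii), $\Upsilon-c$ and all its derivatives are $O(e^{-|X|})$. Along this graph the time increment is $\dif X/\p_Y\Psi_G=\p_c\Upsilon\,\dif X$. The total time spent in $A\le|X|\le G$ is therefore $2(G-A)+O(e^{-A})$, and its derivatives in $c$ are $O(e^{-A})$.

\smallskip\noindent\emph{The inner part.}
For $|X|\le A$ we have $\Psi_G=\Psi$. The level set $\Sigma\cap\{\Psi=c\}$ contains no critical point, stays away from $\p\Sigma$, and has exactly one end on each side. Its component coming from $X=-\infty$ must therefore run to $X=+\infty$.

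For $c\in I$ these curves foliate a simply connected open set on which $\Psi$ is harmonic. There $V=\nabla\Phi$, and $w=\Phi+i\Psi$ is a holomorphic function of $z=X+iY$. Along each curve, $\Phi$ increases from $-\infty$ to $\infty$ at the rate $|V|^2$. So $w$ maps the set conformally onto $\R\times I$. Let $z(w)$ be the inverse map and put $m=|z'|^2=|V|^{-2}$. The time spent in $|X|\le A$ is
\[
T_{\rm in}(c)=\int_{\Phi_-(c)}^{\Phi_+(c)}m(\Phi,c)\,\dif\Phi,
\]
where $\Phi_\pm(c)$ is the potential at the point where the curve meets $X=\pm A$. We have $\Phi'_\pm=V_2/V_1$ at this point. Hence $\Phi_\pm'$ and $\Phi_\pm''$ are $O(e^{-A})$, and $\Phi_+-\Phi_-$ is bounded on $I$.

Since $\Delta_wm=4|z''|^2$, differentiation gives
\[
T_{\rm in}''(c)=4\int_{\Phi_-}^{\Phi_+}|z''|^2\,\dif\Phi+\Big[-m_\Phi+2m_c\Phi_\pm'+m_\Phi(\Phi_\pm')^2+m\Phi_\pm''\Big]_-^+ .
\]
The boundary terms are $O(e^{-A})$. For large $X$ we have $|w''|=\hat\phi_1e^{-X}+O(e^{-2X})$ and $w'=1+O(e^{-X})$, and $z''=-w''/(w')^3$. The part of the curve in a fixed strip $R\le X\le R+1$ therefore contributes to the integral at least a positive constant, independent of $c$ and of $A\ge R+1$. We fix $A$ so large that this constant dominates all the terms $O(e^{-A})$, including those from the outer parts. This proves $T''\ge1/C$.

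\smallskip\noindent\emph{Upper bounds.}
Lemma~\ref{l:row}(iii) gives $|z'|\le C/\delta(c)$ on the line $\Psi=c$. Cauchy's estimates on discs of radius $\delta(c)/2$ give $|\nabla_w^km|\le C\delta(c)^{-2-k}$ for $k\le2$. In the inner part, $\Theta$ is the outer time up to $X=-A$ plus $\int_{\Phi_-(\Psi)}^\Phi m\,\dif\Phi$. The derivatives of $w$ with respect to $z$ are bounded. Together with the estimates for the outer parts, this gives the remaining bounds on $T$ and $\Theta$. The formulas for $\Theta$ follow since $V_G=e_1$ for $|X|\ge3G/4$.
\end{proof}

\section{Estimates for the grid}\label{s:B}

\begin{proof}[Proof of Lemma~\ref{l:grid}]
Take $G=1/r$ and place $N$ truncated rows one behind the other. That is, let
\[
\tilde\Psi(X,Y)=\Psi_G\big(X-(2k+1)G,Y\big)\qquad\text{for }2kG\le X\le2(k+1)G,\quad0\le k<N,
\]
and $\tilde\Psi=Y$ outside $0\le X\le2NG$. Put $\tilde V=(\p_Y\tilde\Psi,-\p_X\tilde\Psi)$ and $b_r(z)=\tilde V(z/\ell)$. The grid has width $2NG\ell=2r^{21}$, and $b_r=e_1$ within distance $G\ell/4\ge\ell$ of its ends. The function $\tilde\Psi-Y$ is periodic in $Y$ and compactly supported in $X$, so $b_r-e_1$ has zero integral. With \eqref{trunc}, this proves (a).

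Let $T$ be the function from Lemma~\ref{l:delay}, and define
\[
\cB=\{c:\delta(c)\le r\}\cup\{c\notin\cZ:|T'(c)|\le r\}.
\]
A period contains a bounded number of components of $\R\setminus\cZ$, and $T''\ge1/C$ on each of them. Hence $|\cB\cap[0,2\pi]|\le Cr$. A period also splits into a bounded number of intervals on which $T$ is monotone, and $|T'|\ge r$ outside $\cB$. This proves (b).

For (c), define on the $k$-th cell
\[
\tilde\Theta(X,Y)=\Theta\big(X-(2k+1)G,Y\big)+kT(\tilde\Psi),
\]
and put $\tilde\Theta=X$ for $X\le0$. By Lemma~\ref{l:delay} the pieces match smoothly on the set $\tilde\cO$ of trajectories which cross the grid. There $\tilde V\cdot\nabla\tilde\Theta=1$, and $\tilde\Theta=NT(\tilde\Psi)$ on $X=2NG$. Where $\delta(\tilde\Psi)\ge r/2$ and $X\le2NG$, we have
\begin{equation}\label{theta}
\tilde\Theta\le NT(\tilde\Psi)\le Cr^{-6},\qquad|\nabla\tilde\Theta|+|\nabla^2\tilde\Theta|\le CNr^{-4}=Cr^{-8}.
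\end{equation}

The rescaled process $\tilde Z(s)=Z(\ell s)/\ell$ starts at $(0,c)$ and has drift $\tilde V$ and diffusivity $\kappa=\nu/\ell$. Let $\tau$ be the first time at which $X=2NG$, or $|\tilde\Psi(\tilde Z)-c|=r/2$, or $s=r^{-7}$. The crossing trajectories with $|\tilde\Psi-c|\le r/2$ form a closed subset of the open set $\tilde\cO$. Hence $\tilde Z$ stays in $\tilde\cO$ up to time $\tau$. Put
\[
\sigma=\sqrt{\kappa r^{-7}}=\sqrt\nu\,r^{-33/2},
\]
so that $\sigma\le r^{35}$ because $\nu\le\ell^4$.

Apply It\^o's formula to $\tilde\Psi(\tilde Z(s))-c$ and to $\tilde\Theta(\tilde Z(s))-s$ on $[0,\tau]$. The transport terms cancel. The martingale parts have quadratic variations at most $C\sigma^2$ and $Cr^{-16}\sigma^2$. The It\^o corrections are at most $C\sigma^2$ and $Cr^{-8}\sigma^2$. By Doob's inequality, with probability at least $1-Cr^2$,
\[
|\tilde\Psi(\tilde Z(s))-c|\le\sigma/r,\qquad|\tilde\Theta(\tilde Z(s))-s|\le r^{-9}\sigma\qquad\text{for all }s\le\tau .
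\]
On this event, for small $r$, the first bound excludes $|\tilde\Psi-c|=r/2$. The second bound and \eqref{theta} exclude $\tau=r^{-7}$. So $\tau$ is the time at which the process reaches $X=2NG$. The second bound also shows that $X\ge-1$ up to this time. Finally, \eqref{T} gives
\[
|\tau-NT(c)|\le r^{-9}\sigma+CNr^{-4}\sigma/r\le Cr^{-9}\sigma .
\]
In the original variables, $\zeta=\ell\tau\le r^{19}$ and
\[
|\zeta-N\ell\,T(c)|\le C\ell r^{-9}\sigma=C\sqrt{r\nu}\le\sqrt\nu
\]
for small $r$. This proves (c).
\end{proof}

\end{document}
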